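\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate,booktabs}
\usepackage[margin=1.2in]{geometry}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}^1(\mathbb{C})}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\ol}{\overline}

\title{On the simplicial volume of products with a 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simplicial volume of the product of a fixed closed manifold with a closed 3-manifold $N$ is proportional to that of $N$, and compute the constant for surfaces by means of the dilogarithm. This determines the simplicial volume of all products of dimension five, and gives sharp lower bounds for fibre bundles.
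\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{simplicial volume} of a closed manifold $M$, always assumed to be connected and oriented, is
\[\|M\| = \inf\Big\{\textstyle\sum_\sigma |a_\sigma| \;\Big|\; \sum_\sigma a_\sigma \sigma \text{ is a real singular cycle representing } [M]\Big\}.\]
It was introduced by Gromov \cite{Gro}, who showed that for manifolds $P$ and $N$ of dimensions $p$ and $n$ one has
\[\|P\|\,\|N\| \le \|P \times N\| \le \tbinom{p+n}{n}\|P\|\,\|N\|.\]
This leaves the problem of whether $\|P\times N\|$ can be expressed in terms of its factors, and by what formula. Bucher \cite{BuH2} solved it for two surfaces, where the answer is $\frac32\|P\|\|N\|$. We solve the next case.

Let $v_3 = 1.0149416\ldots$ be the volume of the regular ideal tetrahedron. Let $D$ be the Bloch--Wigner dilogarithm, let $\zeta$ be the root of $x^3=x+1$ with negative imaginary part, and set
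\[W = D(\zeta^2) = 0.9427073\ldots.\]
This number is the volume of the Weeks manifold.

\begin{atheorem}\label{thm:product} Let $P$ be a closed manifold.
\begin{enumerate}[(i)]
\item There is a constant $c(P)$ such that $\|P\times N\| = c(P)\,\|N\|$ for every closed $3$-manifold $N$.
\item If $P=\Sigma$ is a surface, then for every closed $3$-manifold $N$
\[\|\Sigma\times N\| = \frac{2v_3}{W}\,\|\Sigma\|\,\|N\|, \qquad \frac{2v_3}{W} = 2.1532\ldots.\]
\end{enumerate}
\end{atheorem}

Bucher also proved that, in dimensions at most four, the total space of a bundle has at least the simplicial volume of the product \cite{BuBundles}. We extend this by one dimension.

\begin{atheorem}\label{thm:bundles}
Let $F\to E\to B$ be a smooth oriented bundle of closed manifolds with $\dim E=5$. If $\dim F=3$, assume that $F$ is irreducible. Then $\|E\|\ge\|F\times B\|$.
\end{atheorem}

\begin{remark*}\,
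\begin{enumerate}[(i)]
\item For hyperbolic $N$, Theorem \ref{thm:product} (i) is a case of the proportionality principle. The usual additivity theorems \cite{Gro,BBFIPP} do not reduce the general case to this one, since $P\times S^2$ and $P\times T^2$ need not have amenable fundamental groups.
\item Hoster and Kotschick \cite{HK} proved $\|E\|\ge\|F\|\|B\|$ for surface bundles, and Bucher \cite{BuBundles} improved the constant. Heuer and L\"oh \cite{HL} extended the formula for two surfaces to all homology classes of degree two, and Meng \cite{Meng} gave a lower bound for three surfaces.
\item We do not know whether Theorem \ref{thm:bundles} holds for reducible $3$-dimensional fibres.
\end{enumerate}
\end{remark*}

The proofs use bounded cohomology. For Theorem \ref{thm:product} (i) we move bounded cocycles back and forth between $\pi_1(P)\times\pi_1(N)$ and $\pi_1(P)\times\PSL_2(\C)$ without increasing their norms. One direction is the transfer. In the other, the holonomies of the hyperbolic pieces of $N$ need not fit together to a representation, so we glue them at random (Proposition \ref{prop:tree}).

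For Theorem \ref{thm:product} (ii) we may then assume that $N$ is hyperbolic, and must find the norm of the cup product of the orientation cocycle of the circle with the volume cocycle of $\HH^3$. As in \cite{BuH2}, we bound it from below by evaluating on one ideal simplex all of whose faces have an orientation-reversing symmetry. The vertices of ours form an exceptional sequence, in the sense of Lenstra \cite{Len}, in the cubic field of discriminant $-23$. For the matching bound we correct the cup product by a coboundary that depends nonlinearly on volumes and dihedral angles. That the result has the right norm is an inequality for six points on the Riemann sphere, proved in Appendix \ref{sec:inequality}. Theorem \ref{thm:bundles} follows by applying the random gluing to this cocycle.

\subsection{Applications} We record some consequences.
\begin{enumerate}[(a)]
\item Together with \cite{BuH2}, Theorem \ref{thm:product} expresses the simplicial volume of every product of dimension at most five in terms of its factors. For example, the product of the Weeks manifold with a surface of genus $g\ge1$ has simplicial volume $8g-8$.
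\item For every closed $P$ and all closed $3$-manifolds $N$ and $N'$ we have $\|P\times(N\# N')\|=\|P\times N\|+\|P\times N'\|$.
\item For every $k$ there is a constant $c_k$ with $\|N_1\times\cdots\times N_k\| = c_k\|N_1\|\cdots\|N_k\|$ for all closed $3$-manifolds $N_i$: apply Theorem \ref{thm:product} (i) to one factor at a time.
\item By the proportionality principle, every closed manifold $M$ covered by $\HH^2\times\HH^3$, irreducible or not, has $\|M\|=2\,\vol(M)/(\pi W)$.
\end{enumerate}

\section{Bounded cohomology and the transfer}

In this section we recall what we need from bounded cohomology, for which \cite{Fri,Mon} are our references, and construct the gluing map. Throughout $G=\PSL_2(\C)$.

\subsection{Bounded cocycles}\label{sec:cocycles}
Cochains on a group $\Gamma$ are invariant real functions on $\Gamma^{n+1}$, and $H^*_b(\Gamma)$ is the cohomology of the bounded ones. Groups are discrete unless we speak of continuous cochains. By Gromov's duality principle, $\|M\|$ is the least constant such that
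\begin{equation}\label{eqn:duality}|\langle\varphi,[M]\rangle|\le\|M\|\,\|\varphi\|_\infty\end{equation}
for all bounded cocycles $\varphi$ on $\pi_1(M)$.

Suppose that $\Gamma$ acts on a Borel space $Y$, that $c$ is a bounded invariant Borel cocycle on $Y$, and that $\nu$ is a probability measure on $Y$. Then
\[(\gamma_0,\ldots,\gamma_n)\longmapsto\int c(\gamma_0y_0,\ldots,\gamma_ny_n)\,d\nu(y_0)\cdots d\nu(y_n)\]
is a cocycle on $\Gamma$. By the prism homotopy, its bounded class does not depend on $\nu$. In particular all orbit maps give the same class, and for these no measurability is needed.

Let $P$ be a closed $p$-manifold with fundamental group $\Pi$, and fix a cycle $z_P$ in the bar complex of $\Pi$ representing $[P]$. For a bounded $(p+3)$-cocycle $\varphi$ on $\Pi\times\Gamma$, the shuffle product gives a bounded $3$-cocycle on $\Gamma$,
\[\varphi_P(\gamma_0,\ldots,\gamma_3)=\varphi\big(z_P\times(\gamma_0,\ldots,\gamma_3)\big),\qquad\text{with}\qquad\langle\varphi_P,\alpha\rangle=\langle\varphi,[P]\times\alpha\rangle.\]

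\subsection{The pieces of a 3-manifold}\label{sec:pieces}
Cut a closed $3$-manifold $N$ along the spheres of a prime decomposition and the tori of the JSJ decompositions, and cap off the spheres. By geometrisation each resulting piece $N_i$ is Seifert fibred or has hyperbolic interior. The group $\pi_1(N)$ acts on a tree whose vertex stabilisers are the conjugates of the groups $\Gamma_i=\pi_1(N_i)$, and whose edge stabilisers are trivial or $\Z^2$ \cite{AFW}. By \cite{Gro,Soma}, the Seifert pieces have zero relative simplicial volume and
\begin{equation}\label{eqn:soma}v_3\|N\|=\sum_{N_i\text{ hyperbolic}}\vol(N_i).\end{equation}

Spheres and tori have no bounded cohomology in positive degrees. Hence $H^3_b(\Gamma_i)\cong H^3_b(N_i,\partial N_i)$, so a class in $H^3_b(\Gamma_i)$ can be paired with the relative fundamental class $[N_i]$. This pairing vanishes for Seifert pieces. Likewise a class $\psi\in H^3_b(\pi_1(N))$ lifts uniquely to a class relative to the cutting surfaces, and so
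\begin{equation}\label{eqn:additive}\langle\psi,[N]\rangle=\sum_{N_i\text{ hyperbolic}}\langle\psi|_{\Gamma_i},[N_i]\rangle.\end{equation}

\subsection{The transfer}
Let $v$ be the signed volume of geodesic tetrahedra with vertices in $\HH^3\cup\PP$. Its class $[v]$ spans the third continuous cohomology of $G$. Let $\Lambda\subset G$ be a torsion-free lattice with quotient $Q=\Lambda\backslash\HH^3$, and choose a Borel map $r\colon G\to\Lambda$ with $r(\lambda g)=\lambda r(g)$. For any group $\Pi$, the transfer of a bounded cochain $\varphi$ on $\Pi\times\Lambda$ is the cochain on $\Pi\times G$ given by
\[T\varphi\big((p_0,g_0),\ldots,(p_n,g_n)\big)=\int_{\Lambda\backslash G}\varphi\big((p_0,r(gg_0)),\ldots,(p_n,r(gg_n))\big)\,dg,\]
where $dg$ is the invariant probability measure. It is continuous in the $g_j$. The map $T$ is a cochain map of norm at most one, and $(T\varphi)_P=T(\varphi_P)$. For trivial $\Pi$ we have the following \cite{BBI}, whether or not $Q$ is compact.

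\begin{theorem}[Bucher--Burger--Iozzi]\label{thm:bbi}
For a bounded $3$-cocycle $\psi$ on $\Lambda$, the continuous cohomology class of $T\psi$ is $\frac{\langle\psi,[Q]\rangle}{\vol(Q)}\,[v]$.
\end{theorem}

The transfer is left inverse to restriction \cite[Section 8.6]{Mon}. Hence a bounded continuous cocycle $\psi$ on $G$ of class $t[v]$ satisfies
\begin{equation}\label{eqn:restrict}\langle\psi|_\Lambda,[Q]\rangle=t\,\vol(Q).\end{equation}

\subsection{Gluing along a tree}
The next result uses averaging over amenable edge groups, in the spirit of \cite{Gro,BBFIPP}. What is specific to it is that all vertex groups map to the same group $G$, and this is what allows an arbitrary extra factor $\Pi$.

\begin{proposition}\label{prop:tree}
Let a countable group $\Gamma$ act on a tree without inversions. Let $\Gamma_i$ be the stabilisers of representatives of the orbits of vertices, and let $\rho_i\colon\Gamma_i\to G$ be homomorphisms under which the stabilisers of the adjacent edges have amenable images. Then for every group $\Pi$ there is a cochain map $\Phi$ of norm at most one, from bounded cochains on $\Pi\times G$ to bounded cochains on $\Pi\times\Gamma$, such that:
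\begin{enumerate}[(i)]
\item $(\Phi\varphi)_P=\Phi(\varphi_P)$ if $\Pi=\pi_1(P)$;
\item $\Phi(\alpha\cup\psi)=\alpha\cup\Phi\psi$ for bounded cochains $\alpha$ on $\Pi$ and $\psi$ on $G$;
\item for a bounded cocycle $\psi$ on $G$, the classes of $(\Phi\psi)|_{\Gamma_i}$ and $\rho_i^*\psi$ in $H^*_b(\Gamma_i)$ agree.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y=\bigsqcup_i\Gamma\times_{\Gamma_i}G$. This $\Gamma$-set maps equivariantly to the set of vertices. The fibre $Y_w$ over a vertex $w$ is a right $G$-torsor, and $\Gamma$ acts by isomorphisms of torsors. Orient the edges $\Gamma$-invariantly, and for an edge $e$ from $w$ to $w'$ let $I_e$ be the set of isomorphisms $Y_w\to Y_{w'}$.

The stabiliser of $e$ acts on $I_e$ through an amenable group. So there are finitely supported probability measures $\mu_{e,k}$ on $I_e$ that are asymptotically invariant under it as $k\to\infty$. Choose them for one edge in each orbit, and move them to the other edges by fixed elements of $\Gamma$. Then
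\begin{equation}\label{eqn:folner}\|\gamma_*\mu_{e,k}-\mu_{\gamma e,k}\|_1\longrightarrow0\qquad\text{for each $\gamma$ and each $e$.}\end{equation}

Given $y_0,\ldots,y_n\in Y$, take a finite subtree containing their images, and for each of its edges choose an element of $I_e$ independently with law $\mu_{e,k}$. This identifies all torsors over the subtree with one another, and thus turns $(y_0,\ldots,y_n)$ into a random tuple $(g_0,\ldots,g_n)$ in $G$, well defined up to left translation. Its law does not depend on the subtree. Fix a nonprincipal ultrafilter and take the limit of expectations along it:
\[\widetilde\varphi\big((p_0,y_0),\ldots,(p_n,y_n)\big)=\lim_k\mathbb{E}\,\varphi\big((p_0,g_0),\ldots,(p_n,g_n)\big).\]
The map $\varphi\mapsto\widetilde\varphi$ commutes with the differential and does not increase norms. The cochain $\widetilde\varphi$ is $\Pi$-invariant, and it is $\Gamma$-invariant by \eqref{eqn:folner}, as each of its values involves only finitely many edges.

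Let $\Phi\varphi$ be the pullback of $\widetilde\varphi$ along a fixed orbit map $\Gamma\to Y$. The construction leaves the variables $p_j$ alone, which gives (i) and (ii). For (iii) we may use the orbit of $[1,1]\in\Gamma\times_{\Gamma_i}G$ instead. Then $\gamma\in\Gamma_i$ is sent to $[1,\rho_i(\gamma)]$. These points lie in a single torsor, so the pullback is $\rho_i^*\psi$.
\end{proof}

\section{The proof of Theorem \ref{thm:product} (i)}

Fix a closed hyperbolic $3$-manifold $Q=\Lambda\backslash\HH^3$, and put $\Pi=\pi_1(P)$ and $C=\|P\times Q\|/\vol(Q)$. We prove that $\|P\times N\|=Cv_3\|N\|$.

\begin{proof}[Proof of Theorem \ref{thm:product} (i)]
Let $\varphi$ be a $(p+3)$-cocycle on $\Pi\times\pi_1(N)$ with $\|\varphi\|_\infty\le1$, and let $N_i$ be a hyperbolic piece. Restrict $\varphi$ to $\Pi\times\Gamma_i$, transfer it to $\Pi\times G$, and restrict it to $\Pi\times\Lambda$. By Theorem \ref{thm:bbi}, the value of the resulting cocycle on $[P\times Q]$ is
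\[\langle\varphi_P|_{\Gamma_i},[N_i]\rangle\,\vol(Q)/\vol(N_i).\]
By \eqref{eqn:duality} we get $|\langle\varphi_P|_{\Gamma_i},[N_i]\rangle|\le C\,\vol(N_i)$. Summing with \eqref{eqn:additive} and \eqref{eqn:soma} gives $|\langle\varphi,[P\times N]\rangle|\le Cv_3\|N\|$. Thus $\|P\times N\|\le Cv_3\|N\|$.

Conversely, let $\varphi$ be a $(p+3)$-cocycle on $\Pi\times\Lambda$ with $\|\varphi\|_\infty\le1$, and put $t=\langle\varphi,[P\times Q]\rangle/\vol(Q)$. Then $(T\varphi)_P$ has class $t[v]$. Apply Proposition \ref{prop:tree} to the tree of Section \ref{sec:pieces}. Take $\rho_i$ to be the holonomy, compatible with the orientation, for hyperbolic pieces, and trivial for the others. By \eqref{eqn:additive} and \eqref{eqn:restrict},
\[\langle\Phi T\varphi,[P\times N]\rangle=\sum_{N_i\text{ hyperbolic}}\langle(T\varphi)_P|_{\Gamma_i},[N_i]\rangle=t\,v_3\|N\|.\]
Hence $\|P\times N\|\ge t\,v_3\|N\|$, and by \eqref{eqn:duality} the supremum of the possible $t$ is $C$.
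\end{proof}

\section{The proof of the upper bound in Theorem \ref{thm:product} (ii)}

Both sides of Theorem \ref{thm:product} (ii) vanish unless $\Sigma$ is hyperbolic, and by part (i) we may take $N$ to be hyperbolic. Then $\vol(\Sigma\times N)=\pi v_3\|\Sigma\|\|N\|$. In this section we prove that $\|\Sigma\times N\|\le2\,\vol(\Sigma\times N)/(\pi W)$.

\subsection{The product cocycle}
We use the cross-ratio
\[[a,b,c,d]=\frac{(a-c)(b-d)}{(a-d)(b-c)},\qquad\text{so that}\qquad v(a,b,c,d)=D([a,b,c,d])\]
for distinct points of $\PP$. Recall from \cite{Zag} that $|D|\le v_3$, that $D(\ol u)=D(1-u)=D(1/u)=-D(u)$, and that $D(u^2)=2D(u)+2D(-u)$.

Let $\ori\colon(S^1)^3\to\{0,\pm1\}$ be the orientation cocycle, so that $\pi\cdot\ori$ is the signed area of ideal triangles. On $\mathcal B=S^1\times\PP$ consider the alternating cocycle
\[\Omega=\mathrm{Alt}(\ori\cup v).\]
Area and volume are bounded cocycles on the compactified hyperbolic spaces. So by Section \ref{sec:cocycles}, the cocycle $\pi\Omega$ represents the volume class of $\HH^2\times\HH^3$.

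Let $z_0,\ldots,z_5\in\PP$ be distinct, with indices in $\Z/6$. For even $a$ put
\[X_a=[z_{a+2},z_{a+3},z_{a+4},z_{a+5}],\qquad Y_a=[z_a,z_{a+2},z_{a+3},z_{a+4}],\]
and for odd $a$ let $X_a$ and $Y_a$ be the \emph{complex conjugates} of these expressions.

\begin{lemma}\label{lem:formula}
If $x_0,\ldots,x_5\in S^1$ are distinct and in positive cyclic order, then
\[\Omega\big((x_0,z_0),\ldots,(x_5,z_5)\big)=\frac1{30}\sum_{a\in\Z/6}\big(2D(X_a)+D(Y_a)\big).\]
\end{lemma}

\begin{proof}
An alternating $k$-cocycle $c$ on $\{0,\ldots,5\}$ can be written as $c(i_0,\ldots,i_k)=\hat c(e_{i_1}-e_{i_0},\ldots,e_{i_k}-e_{i_0})$, for an alternating $k$-form $\hat c$ on the vectors in $\R^6$ with coordinate sum zero. In the alternation of $\ori\cup v$, average first over the permutations for which the two factors share a given vertex. For each choice of that vertex the result is $\frac{2!\,3!}{5!}(\widehat\ori\wedge\hat v)(e_1-e_0,\ldots,e_5-e_0)$. Hence
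\[\Omega=\frac1{10}\sum_{1\le i<j\le5}t_{ij},\qquad t_{ij}=(-1)^{i+j+1}v(z_0,\ldots,\widehat{z_i},\ldots,\widehat{z_j},\ldots,z_5)\quad(i<j).\]
Put $t_{ji}=-t_{ij}$. The cocycle identity for $v$ says that $\sum_jt_{ij}=0$ for every $i$. So we may include the terms with $i=0$ in the sum, and $\sum_{i<j}(j-i)t_{ij}=0$. Therefore
\[10\,\Omega=\sum_{0\le i<j\le5}\Big(1-\frac{j-i}3\Big)t_{ij}=\frac23\sum_at_{a,a+1}+\frac13\sum_at_{a-1,a+1}.\]
Finally, $t_{a,a+1}=D(X_a)$ and $t_{a-1,a+1}=D(Y_a)$ because $v$ is alternating.
\end{proof}

\subsection{An extremal simplex}
Let $\mathcal G=\mathrm{Isom}(\HH^2)\times\mathrm{Isom}(\HH^3)$, and let $\R_\epsilon$ be the real line with $\mathcal G$ acting by the orientation character. Let $\rho=1.3247179\ldots$ be the real root of $x^3=x+1$. Consider the six points
\[\sigma=\big((0,0),\,(1,1),\,(\rho,\zeta),\,(\rho^2,\zeta^2),\,(\rho^3,\zeta^3),\,(\infty,\infty)\big)\in\mathcal B^6.\]

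\begin{lemma}\label{lem:simplex}
We have $\Omega(\sigma)=W/2$. Moreover $\delta b(\sigma)=0$ for every alternating $\mathcal G$-equivariant function $b\colon\mathcal B^5\to\R_\epsilon$.
\end{lemma}

\begin{proof}
A M\"obius transformation over $\mathbb{Q}(\rho)$ gives an element of $\mathcal G$ through the embeddings $\rho\mapsto\rho$ and $\rho\mapsto\zeta$. We have $\rho^2-1=\rho^{-1}$ and $\rho^2-\rho=\rho^{-3}$. It follows that $x\mapsto(x-\rho^3)/(x-\rho^2)$ shifts the vertices of $\sigma$ by two places.

So $X_a$ and $Y_a$ depend only on the parity of $a$, and we compute
\[X_0=Y_2=\zeta^2,\qquad \ol X_1=\zeta,\qquad \ol Y_1=1+\zeta.\]
Since $1/(1-\zeta^2)=-\zeta$, we have $D(-\zeta)=W$. Then $D(1+\zeta)=-W$, and the duplication formula gives $D(\zeta)=-W/2$. By Lemma \ref{lem:formula}, $\Omega(\sigma)=\frac3{30}(2W+W+W+W)=W/2$.

The map $x\mapsto\rho^2/x$ permutes $\{0,1,\rho,\rho^2,\infty\}$ by an even permutation, and $x\mapsto\rho^4/x$ does the same for $\{0,\rho,\rho^2,\rho^3,\infty\}$. Both reverse the orientation of $\HH^2$ and preserve that of $\HH^3$. So $b$ vanishes on these two faces of $\sigma$, and by the shift it vanishes on all six.
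\end{proof}

To use this we need to know that the volume class has only one bounded lift. Bucher proved the analogous statement for $\HH^2\times\HH^2$ \cite{BuH2}.

\begin{lemma}\label{lem:unique}
The continuous bounded cohomology of $\mathcal G$ with coefficients in $\R_\epsilon$ has dimension at most one in degree five.
\end{lemma}

\begin{proof}
Let $C^{a,b}$ be the space of classes in $L^\infty((S^1)^{a+1}\times\PP^{b+1};\R_\epsilon)$ that are alternating in each of the two sets of variables. These modules are relatively injective, because $\mathcal G$ acts amenably on the underlying spaces \cite[Theorem 5.7.1]{Mon}. Integrating out the first variable of each set contracts the augmented total complex on continuous vectors, as in \cite[Lemma 7.5.5]{Mon}. So the invariants of the total complex compute continuous bounded cohomology \cite[Theorem 7.2.1]{Mon}.

The group $\PSL_2(\R)$ is transitive on pairs of distinct points of $S^1$. So for $a\le1$ an invariant element of $C^{a,b}$ does not depend on the first set of variables, and a reflection of $\HH^2$ shows that it is zero. In the same way there are no invariants for $b\le2$. In total degree five only $(a,b)=(2,3)$ remains. Its cocycles have the form $\ori\otimes f$, with $f$ a $G$-invariant measurable $3$-cocycle on $\PP$. By a theorem of Bloch, such an $f$ is a multiple of $v$ \cite[Theorem 7.4.4]{Blo}; see also \cite{BM}.
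\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:product} (ii)]
By \cite[Theorem 2]{BuProp}, the ratio $\vol(\Sigma\times N)/\|\Sigma\times N\|$ is the infimum of the norms of the continuous cocycles $c$ on the identity component of $\mathcal G$ that represent the volume class. Averaging over the components, we may take $c$ to be a bounded cocycle on $\mathcal G$ with values in $\R_\epsilon$. By Lemma \ref{lem:unique}, it has the same bounded class as the cup product of area and volume.

Now regard $\mathcal G$ as a discrete group. The stabilisers of its action on $\mathcal B$ are virtually solvable, so its bounded cohomology is computed isometrically by bounded alternating equivariant cochains on $\mathcal B$ \cite[Chapter 4]{Fri}. There the class of $c$ is represented by $\pi\Omega$. Lemma \ref{lem:simplex} gives
\[\|c\|_\infty\ge\inf_b\|\pi\Omega+\delta b\|_\infty\ge\pi\Omega(\sigma)=\pi W/2.\qedhere\]
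\end{proof}

\section{The proof of the lower bound in Theorem \ref{thm:product} (ii)}\label{sec:lower}

Let $H$ be the group of orientation-preserving homeomorphisms of $S^1$. This section is devoted to the following result.

\begin{theorem}\label{thm:cocycle}
The class of $\ori\cup v$ in $H^5_b(H\times G)$ is represented by a cocycle of norm at most $W/2$.
\end{theorem}

\subsection{An inequality for six points}
For $u$ in the upper half-plane let
\[\theta_1(u)=\arg u,\qquad\theta_2(u)=\arg\tfrac1{1-u},\qquad\theta_3(u)=\arg\big(1-\tfrac1u\big)\]
be the angles of the triangle with vertices $0,1,u$. Put $m=\log\rho$, and let $\kappa$ be the supremum of $D-m\theta_2$ on the upper half-plane. Define
\[\chi=\max\{0,\;D+m(\theta_1-\theta_2)+\kappa-2W\}\]
on the upper half-plane and $\chi=0$ elsewhere, and set $D_\pm=D\pm\chi$. Let $u^*=\ol u/(\ol u-1)$. This operation preserves the upper half-plane, $D$ and $\theta_2$, and exchanges $\theta_1$ with $\theta_3$. For six distinct points of $\PP$ put
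\[R_a=D_+(X_a)+D_-(Y_{a+1}^*),\qquad L_a=D_+(X_{a-1})+D_-(Y_{a-1}).\]

\begin{proposition}\label{prop:inequality}
We have $\sum_{a\in\Z/6}\max\{v_3,R_a,L_a\}\le12\,W$.
\end{proposition}

The proof is given in Appendix \ref{sec:inequality}.

\subsection{The correction term}
For a tuple $w=(w_1,\ldots,w_5)$ of distinct points of $\PP$, with indices in $\Z/5$, let $u_k=[w_{k+1},w_{k+2},w_{k+3},w_{k+4}]$ and $D_k=D(u_k)$. The five-term relation says that $\sum_kD_k=0$. Define
\begin{align*}\lambda(w)&=\tfrac15(2D_1+D_2-D_4-2D_5),\\
U(w)&=\tfrac12\max\{v_3,\;D_+(u_1)+D_-(u_2),\;D_+(\ol u_5)+D_-(\ol u_4)\}.\end{align*}
Let $\tau w=(w_2,\ldots,w_5,w_1)$, so that $u_k(\tau w)=u_{k+1}(w)$.

\begin{lemma}\label{lem:beta}
There is a bounded $G$-invariant Borel function $\beta$ of $w$ with $\beta(\tau w)=\beta(w)$, $\beta(\ol w)=-\beta(w)$ and $\lambda-\beta\le U$.
\end{lemma}

\begin{proof}
We first show that for all $j$
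\begin{equation}\label{eqn:pairwise}\lambda(w)-\lambda(\tau^jw)\le U(w)+U(\tau^j\ol w).\end{equation}
The five-term relation gives $\lambda(w)-\lambda(\tau w)=D_1$. So for $j=0,\ldots,4$ the left side equals $0$, $D_1$, $D_1+D_2$, $-D_4-D_5$, $-D_5$. For $j=0,1,4$ this is at most $v_3$, which suffices. For $j=2$ we have
\[2U(w)\ge D_+(u_1)+D_-(u_2),\qquad2U(\tau^2\ol w)\ge D_+(u_2)+D_-(u_1),\]
and we use $D_++D_-=2D$. For $j=3$ the same two inequalities hold with $\tau^3$, $\ol u_5$ and $\ol u_4$ in place of $\tau^2$, $u_1$ and $u_2$.

Now let $b(w)=\max_j(\lambda-U)(\tau^jw)$. Since $\lambda(\ol w)=-\lambda(w)$, applying \eqref{eqn:pairwise} to all rotations of $w$ gives $b(w)+b(\ol w)\le0$. Hence $\beta(w)=\frac12(b(w)-b(\ol w))$ satisfies $\beta\ge b\ge\lambda-U$, and it has the required symmetries.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
Call a tuple in $\mathcal B$ \emph{generic} if both of its projections consist of distinct points. Let $\widetilde\beta$ be the alternating function on generic $5$-tuples that equals $\beta(w_1,\ldots,w_5)$ on $((x_1,w_1),\ldots,(x_5,w_5))$ when the $x_i$ are in positive cyclic order. It is well defined because a $5$-cycle is even. Extend it by zero. It is bounded and $(H\times G)$-invariant, and we put $\Theta=\Omega-\frac1{12}\delta\widetilde\beta$.

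Take a generic $6$-tuple $((x_i,z_i))$ with the $x_i$ in positive cyclic order. Let $w^a=(z_{a+1},\ldots,z_{a+5})$ for even $a$, and let $w^a$ be the conjugate of this tuple for odd $a$. For $w=w^a$ we have
\[u_1=X_a,\qquad u_2=Y_{a+1}^*,\qquad\ol u_4=Y_{a-1},\qquad\ol u_5=X_{a-1}.\]
So Lemma \ref{lem:formula} says that $\Omega=\frac1{12}\sum_a\lambda(w^a)$, while $\delta\widetilde\beta=\sum_a\beta(w^a)$ and $2U(w^a)=\max\{v_3,R_a,L_a\}$. Lemma \ref{lem:beta} and Proposition \ref{prop:inequality} give
\[\Theta=\frac1{12}\sum_a(\lambda-\beta)(w^a)\le\frac1{12}\sum_aU(w^a)\le\frac W2.\]
Conjugating the $z_i$ changes the sign of $\Theta$, and $\Theta$ is alternating. Thus $|\Theta|\le W/2$ on all generic tuples. Finally we pass to a cocycle on $H\times G$ as in Section \ref{sec:cocycles}, with $\nu$ the normalised Lebesgue measure on $\mathcal B$. Almost all tuples in the integral are generic.
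\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:product} (ii)]
For hyperbolic $\Sigma$ and $N$, the value of $\ori\cup v$ on $[\Sigma\times N]$ is $v_3\|\Sigma\|\|N\|$. By Theorem \ref{thm:cocycle} and \eqref{eqn:duality} it is at most $\frac W2\|\Sigma\times N\|$.
\end{proof}

\section{The proof of Theorem \ref{thm:bundles}}

There is nothing to prove if $F$ or $B$ is a point, or if $\|F\times B\|=0$. So we may assume that one of them is a hyperbolic surface $\Sigma$ and the other is a $3$-manifold $N$ with $\|N\|>0$. In each of the two cases we construct a homomorphism $\pi_1(E)\to H\times\Gamma$, with $\Gamma$ as in Proposition \ref{prop:tree}, such that
\begin{equation}\label{eqn:bundle}|\langle\ori\cup\Phi v,[E]\rangle|=v_3\|\Sigma\|\|N\|.\end{equation}
This suffices. Indeed $\ori\cup\Phi v=\Phi(\ori\cup v)$ has a representative of norm at most $W/2$ by Theorem \ref{thm:cocycle}. Hence $\|E\|\ge\frac{2v_3}W\|\Sigma\|\|N\|$, which is $\|F\times B\|$ by Theorem \ref{thm:product}.

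\begin{proof}[Proof of Theorem \ref{thm:bundles} for $F=\Sigma$]
Since $\pi_1(\Sigma)$ has trivial centre, it is a normal subgroup of $\pi_1(E)$. The conjugation action on its boundary circle gives a homomorphism $\pi_1(E)\to H$. This restricts to the Fuchsian action of $\pi_1(\Sigma)$, so $\ori$ takes the value $\pm\|\Sigma\|$ on the fibre. Let $\Gamma=\pi_1(N)$, with the tree and the homomorphisms $\rho_i$ used for Theorem \ref{thm:product} (i). Then $\langle\Phi v,[N]\rangle=v_3\|N\|$ by \eqref{eqn:soma}, \eqref{eqn:additive} and \eqref{eqn:restrict}. Integration along the fibre gives \eqref{eqn:bundle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bundles} for $F=N$]
Let $\Gamma=\pi_1(E)$, and map it to $H$ through the Fuchsian action of $\pi_1(\Sigma)$. The JSJ decomposition of the irreducible manifold $N$ is unique up to isotopy. So the action of the normal subgroup $\pi_1(N)$ on the JSJ tree extends to $\Gamma$. Subdivide the edges to avoid inversions.

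The stabiliser in $\Gamma$ of a hyperbolic vertex acts on the fundamental group of that piece by automorphisms that come from orientation-preserving diffeomorphisms. By Mostow--Prasad rigidity, the holonomy extends to a homomorphism from this stabiliser to $G$. The image of the stabiliser of an adjacent edge fixes a parabolic point, and is therefore solvable. At all other vertices use the trivial homomorphism. Proposition \ref{prop:tree} applies, and as before $\Phi v$ takes the value $v_3\|N\|$ on the fibre. Since $\ori$ is pulled back from the base, \eqref{eqn:bundle} follows.
\end{proof}

\appendix

\section{The six-point inequality}\label{sec:inequality}

Here we prove Proposition \ref{prop:inequality}. We bound the volume of each tetrahedron by an affine function of its angles, and choose these functions so that they cancel by linear relations between the angles. This use of concavity is familiar from the theory of angle structures \cite{Riv}.

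\subsection{One tetrahedron}
For $u$ in the upper half-plane, $D(u)=-\sum_i\int_0^{\theta_i}\log(2\sin t)\,dt$ \cite{Zag}. This is a concave function on the triangle $\theta_1+\theta_2+\theta_3=\pi$ \cite{Riv}. By the law of sines, if $\ell_1,\ell_2,\ell_3$ are the sides of a Euclidean triangle, then $D+\sum_i\theta_i\log\ell_i$ is maximal when each $\theta_i$ is the angle opposite to $\ell_i$.

We have $|\zeta|^2=1/\rho$ and $1/(1-\zeta^2)=-\zeta$. So the triangle of $u=\zeta^2$ has sides $(\rho^{1/2},\rho^{-1},1)$ and satisfies $\theta_1=2\theta_2$. Hence
\begin{equation}\label{eqn:weeks}2D+m(\theta_1-2\theta_2)\le2W\end{equation}
on the upper half-plane. Together with the definitions of $\kappa$ and $\chi$, this gives there
\begin{equation}\label{eqn:sharp}D_+\le\kappa+m\theta_2,\qquad D_-\le2W-\kappa-m(\theta_1-\theta_2).\end{equation}

For $k\in\R^3$ define
\[\Psi(k)=\sup\Big(D+m\sum_ik_i\big(\theta_i-\tfrac\pi3\big)\Big)-v_3.\]
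It does not change if we permute the $k_i$ or add a constant to all of them. In the cases we need, the supremum is attained at the triangle with sides $\rho^{k_i}$. With $m=0.2811995\ldots$ we obtain the following rounded values.
\[
\begin{array}{llccc}
\toprule
k&\text{angles in degrees}&D&\Psi(k)&\text{bound used}\\
\midrule
(0,0,-\frac12)&64.252,\ 64.252,\ 51.497&1.00482&0.01075&0.011\\
(\frac12,0,0)&70.267,\ 54.867,\ 54.867&1.00193&0.01218&0.013\\
(\frac12,0,-\frac12)&75.667,\ 57.330,\ 47.002&0.97930&0.03470&0.035\\
(0,0,-1)&67.825,\ 67.825,\ 44.350&0.97876&0.04063&0.041\\
(1,0,0)&82.960,\ 48.520,\ 48.520&0.95462&0.05236&0.053\\
(1,0,-1)&97.040,\ 48.520,\ 34.440&0.85258&0.14487&0.145\\
(2,0,0)&122.670,\ 28.665,\ 28.665&0.65072&0.25093&0.251\\
\bottomrule
\end{array}
\]
We have $m\pi/3=0.29447\ldots$, and so $\kappa=v_3+\Psi(0,-1,0)-m\pi/3\approx0.76110$. The maximum of $\chi$ is $v_3+\Psi(1,-1,0)+\kappa-2W\approx0.0355$. Where $\chi>0$ we have $D_+\le2v_3+2\Psi(\frac12,-\frac12,0)+\kappa-2W<0.98$. Therefore, everywhere,
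\begin{equation}\label{eqn:crude}D_-\le D\le v_3,\qquad D_+\le v_3,\qquad D_+\le D+0.036.\end{equation}

\subsection{Relations between the angles}
Write $\xi_a^i=\theta_i(X_a)-\pi/3$ and $\eta_a^i=\theta_i(Y_a)-\pi/3$.

\begin{lemma}\label{lem:relations}
Each of the following relations holds when the $X_a$ and $Y_a$ that occur in it lie in the upper half-plane:
\begin{align*}
&\mathsf A_a\colon\ \eta^3_{a-1}-\xi^2_a-\eta^2_{a+1}=\tfrac\pi3,&&\mathsf C_a\colon\ \xi^1_a+\xi^1_{a+3}+\eta^3_a+\eta^3_{a+3}=\tfrac{2\pi}3,\\
&\mathsf B_a\colon\ \eta^1_{a+2}-\xi^2_a-\eta^2_a=\tfrac\pi3,&&\mathsf E_a\colon\ \xi^1_a+\xi^1_{a+3}+\eta^1_{a+1}+\eta^1_{a+4}=\tfrac{2\pi}3,\\
&\mathsf H\colon\ \xi^3_4+\eta^1_4-\xi^3_0-\eta^3_1=0.
\end{align*}
\end{lemma}

\begin{proof}
Replacing $z_i$ by $\ol z_{i+1}$ shifts all indices by one, so we may take $a=0$. Write $(ij|kl)=\arg[z_i,z_j,z_k,z_l]\in\R/2\pi\Z$. Then
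\[(ij|kl)=(kl|ij)=-(ij|lk),\qquad(ij|kl)+(ij|ln)=(ij|kn),\]
and the three angles of $[z_i,z_j,z_k,z_l]$ are $(ij|kl)$, $(ik|lj)$, $(il|jk)$. Conjugation changes their signs. Modulo $2\pi$ we find
\begin{align*}
\theta_2(X_0)+\theta_2(Y_1)&=(53|21)=\theta_3(Y_5),\\
\theta_2(X_0)+\theta_2(Y_0)&=(24|50)=\theta_1(Y_2),\\
\theta_1(X_0)+\theta_3(Y_0)&=(23|05)=-\theta_1(X_3)-\theta_3(Y_3),\\
\theta_1(X_0)+\theta_1(Y_1)&=(45|21)=-\theta_1(X_3)-\theta_1(Y_4),\\
\theta_3(X_0)+\theta_3(Y_1)&=(34|21)=\theta_3(X_4)+\theta_1(Y_4).
\end{align*}
All these angles lie in $(0,\pi)$. So the first, second and fifth lines are equalities of real numbers, and in the other two lines the four angles add up to exactly $2\pi$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:inequality}}
For each $a$ choose one of $v_3$, $R_a$ and $L_a$, and let $S$ be the sum of the six choices. We must show that $S\le12W$. Note that $12W>11.312$ and $12v_3<12.180$.

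\smallskip
\noindent\emph{Step 1.} Suppose that some choice is $v_3$, or that some $X_a$ or $Y_a$ occurring in $S$ is not in the upper half-plane. Then \eqref{eqn:crude} gives $S\le11v_3<12W$. So we may assume that the choices form a cyclic word of length six in $R$ and $L$, and that all $X_a$ and $Y_a$ in $S$ lie in the upper half-plane.

Replacing $z_i$ by $\ol z_{i+1}$ rotates the word, and replacing $z_i$ by $\ol z_{-i}$ exchanges $R_a$ with $L_{-a}$. So we may assume that $R$ occurs at least three times. Up to rotation this leaves nine words: $RRRRRR$, $RLRLRL$, and the seven in Step 3.

\smallskip
\noindent\emph{Step 2.} By \eqref{eqn:sharp}, the terms that occur in $S$ satisfy
\begin{align*}R_a&\le2W+m\big(\theta_2(X_a)+\theta_2(Y_{a+1})-\theta_3(Y_{a+1})\big),\\
L_{a+1}&\le2W+m\big(\theta_2(X_a)+\theta_2(Y_a)-\theta_1(Y_a)\big).\end{align*}
Add the first inequality over the three $a$ of one parity. By the relations $\mathsf A_a$ the angles cancel, so these three $R_a$ add up to at most $6W$. The relations $\mathsf B_a$ give the same bound for three $L_{a+1}$. This proves $S\le12W$ for $RRRRRR$ and $RLRLRL$.

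\smallskip
\noindent\emph{Step 3.} For each remaining word we add up the relations listed below. Their right sides add up to $s\pi/3$.
\[
\begin{array}{llccc}
\toprule
\text{word}&\text{relations}&s&K&0.2944\,s-K\\
\midrule
RRRRRL&\mathsf C_1+\mathsf E_0+\mathsf E_1&6&0.632&1.1344\\
RRLRRL&\mathsf C_1+\mathsf E_0+\mathsf E_1&6&0.468&1.2984\\
RRRRLL&\mathsf C_1+\mathsf E_0+\mathsf B_2&5&0.378&1.0940\\
RRRLLL&\mathsf C_1+\mathsf E_0+\mathsf A_2+\mathsf B_2&6&0.628&1.1384\\
RRLRLL&\mathsf C_1+\mathsf E_0+\mathsf B_1&5&0.359&1.1130\\
RRLLRL&\mathsf C_1+\mathsf E_1+\mathsf A_0+\mathsf B_2&6&0.516&1.2504\\
RRRLRL&\mathsf C_1+\mathsf E_1+\mathsf A_0+\mathsf A_2+\mathsf B_2+\mathsf H&7&0.898&1.1628\\
\bottomrule
\end{array}
\]
The left sides assign to each $Z\in\{X_a,Y_a\}$ a vector of coefficients $k_Z\in\Z^3$, shown in the next table with a bar for a minus sign. Let $n_Z$ be the number of times that $Z$ occurs in $S$. A dagger means $n_Z=2$, a dash means $n_Z=0$, and otherwise $n_Z=1$. Neither $X_5$ nor $Y_0$ occurs. The relations used involve only those $Z$ with $n_Z>0$, so Lemma \ref{lem:relations} applies.
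\[
\begin{array}{l|lllll|lllll}
&X_0&X_1&X_2&X_3&X_4&Y_1&Y_2&Y_3&Y_4&Y_5\\
\hline
RRRRRL&100&200&000&100&200^\dagger&101&100&000&101^\dagger&100\\
RRLRRL&100&200^\dagger&-&100&200^\dagger&101^\dagger&100&-&101^\dagger&100\\
RRRRLL&100&100&0\bar10&100^\dagger&100&101&0\bar10&000^\dagger&201^\dagger&-\\
RRRLLL&100&100&0\bar20^\dagger&100&100&102&0\bar10^\dagger&0\bar10^\dagger&201&-\\
RRLRLL&100&1\bar10^\dagger&-&100^\dagger&100&1\bar11^\dagger&000&100&101^\dagger&-\\
RRLLRL&0\bar10&200^\dagger&0\bar10&-&200^\dagger&0\bar11^\dagger&1\bar10^\dagger&-&101&101\\
RRRLRL&0\bar1\bar1&200&0\bar20^\dagger&-&201^\dagger&0\bar11&1\bar10^\dagger&0\bar10&201&101
\end{array}
\]
The number $K$ in the first table is the upper bound for $\sum_Zn_Z\Psi(k_Z/n_Z)$ obtained from the bounds on $\Psi$. For example, the last row gives
\[1000\,K=53+251+82+70+145+70+41+145+41=898.\]
By the definition of $\Psi$,
\[n_ZD(Z)\le n_Zv_3+n_Z\Psi(k_Z/n_Z)-m\sum_i(k_Z)_i\big(\theta_i(Z)-\tfrac\pi3\big).\]
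We add these inequalities, and apply \eqref{eqn:crude} to the six terms $D_+$ and the six terms $D_-$ in $S$. In all seven cases
\[S\le12v_3+6\cdot0.036+K-\frac{m\pi}3s<12.180+0.216-1.094=11.302<12W.\]
This completes the proof of Proposition \ref{prop:inequality}. \qed

\end{document}
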